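# On the two local Langlands categories with arbitrary coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a non-Archimedean local field, and let $\Lambda$ be any $\mathbb Z_\ell$-algebra, for instance $\mathbb Z_\ell$ or $\overline{\mathbb Q}_\ell$. We show that the category of lisse $\Lambda$-sheaves on $\mathrm{Bun}_G$ is equivalent to Zhu's category of sheaves on the stack of $G$-isocrystals. Gleason, Hamann, Ivanov, Lourenço and Zou proved this for quasi-split groups and torsion coefficients. Our equivalence is symmetric monoidal, natural in $G$, and the identity on every stratum. We deduce that it intertwines the two Bernstein–Zelevinsky dualities, and we prove their conjectural formula for Zhu's duality on a stratum.

## 1. Introduction

The idea is described informally in §1.1. The statements are in §1.2.

### 1.1. Soft introduction

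The automorphic side of the categorical local Langlands conjecture has been built twice. Fargues and Scholze [FS21] use the stack $\mathrm{Bun}_G$ of bundles on the Fargues–Fontaine curve. Zhu [Zhu25] uses the stack $\mathfrak B(G)$ of isocrystals. The two categories are expected to agree; see the introduction of [GIZ25], where the coefficient field is $\overline{\mathbb Q}_\ell$. Gleason, Hamann, Ivanov, Lourenço and Zou [GHILZ26, Theorem 1.2.3] constructed an equivalence $\pitchfork$ when $G$ is quasi-split and the coefficients are killed by a power of $\ell$.

Characteristic zero does not follow by a limit argument, because Hecke algebras are not $\ell$-adically complete. Reduction modulo $\ell$ even kills some non-zero compact objects, such as the cone of $1-\ell T$ on $\text{c-Ind}_{O_E^\times}^{E^\times}\mathbb Z_\ell=\mathbb Z_\ell[T^{\pm1}]$.

We therefore construct a new functor, going from $\mathrm{Bun}_G$ to $\mathfrak B(G)$. An isocrystal on a scheme $X$ gives a family of bundles over an analytic space $X_C$ whose reduction is $X$. The Harder–Narasimhan strata of this family are the tubes of the Newton strata of $X$. So a sheaf coming from $\mathrm{Bun}_G$ is built from sheaves that are constant along tubes. We show that such sheaves give rise to cosheaves on $X$, and Zhu's category is glued from cosheaves.

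This mechanism has a $p$-adic precedent. Abe and Lazda [AL22] attach dual constructible $\mathcal D$-modules to Le Stum's constructible isocrystals [LS16].

### 1.2. Technical introduction

Let $E$ be a non-Archimedean local field of residue characteristic $p$, and let $\ell\ne p$. For $b\in B(G)$ write $j_b:\mathrm{Bun}_G^b\to\mathrm{Bun}_G$ and $i_b:\mathfrak B(G)_b\to\mathfrak B(G)$ for the strata. A representative $\dot b\in G(\breve E)$ identifies sheaves on either stratum with $\mathrm{Rep}(G_b(E))$, the derived category of smooth representations. We always use the same representative on both sides.

**Theorem 1.2.1.** *Let $G$ be a connected reductive group over $E$ and $\Lambda$ a $\mathbb Z_\ell$-algebra. There is a $\Lambda$-linear symmetric monoidal equivalence*
$$\Theta_G:\ (\mathcal D_{\rm lis}(\mathrm{Bun}_G,\Lambda),\otimes)\ \xrightarrow{\ \simeq\ }\ (\mathrm{Shv}^!(\mathfrak B(G),\Lambda),\otimes^!)$$
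*with the following properties.*

1. *For all $b\in B(G)$, we have $i_b^!\Theta_G\simeq j_b^*$ and $\Theta_Gj_{b!}\simeq i_{b*}$.*
2. *For every homomorphism $f:H\to G$ of connected reductive groups, we have $\Theta_Hf^*\simeq f^!\Theta_G$.*

Both categories carry a duality on compact objects: $\mathbb D_{\rm BZ}$ on $\mathrm{Bun}_G$, and Zhu's $\mathbb D^{\rm can}$ on $\mathfrak B(G)$. On the stratum $b$, each differs from the cohomological duality of $G_b(E)$ by a shift and a character. The character $\delta_b^{\rm FS}$ was computed by Hamann and Imai [HI24]. The character $\delta_b^{\rm Zhu}$ is shown to be weakly unramified in [GHILZ26].

**Theorem 1.2.2.** *On compact objects, $\Theta_G\circ\mathbb D_{\rm BZ}\simeq\mathbb D^{\rm can}\circ\Theta_G$. Moreover $\delta_b^{\rm Zhu}=\delta_b^{\rm FS}$ for all $b\in B(G)$.*

The second assertion is [GHILZ26, Assumption/Conjecture 8.3.7]. It shows that the twist $\chi_b$ in their description of $\pitchfork$ is trivial.

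Our proof does not use the main theorem of [GHILZ26], and it gives a new proof of the equivalence for torsion coefficients. Where $\pitchfork$ is defined, $\pitchfork\circ\Theta_G$ is an autoequivalence that induces the identity on every stratum. We do not prove that it is isomorphic to the identity functor. We also do not address linearity for the spectral action.

### 1.3. Construction of $\Theta$

An object of $\mathrm{Shv}^!(X)$ is an exact functor on constructible complexes. Given $X\to\mathfrak B(G)$, with associated map $\sigma:X_C\to\mathrm{Bun}_G$, we send a sheaf $A$ on $\mathrm{Bun}_G$ to the functor
$$F\longmapsto R\Gamma(X_C,\,F^{\rm an}\otimes\sigma^*A).$$
The work is to show that this commutes with pullback in $X$ and with tensor products. Taking $X$ to be a point then computes the stalks of $\Theta$.

### 1.4. Why is $\Theta$ an equivalence?

The stalk formula shows that $\Theta$ matches two families of compact generators. It remains to compare maps out of them. On the schematic side, these maps are computed by the cohomology of a stack of shtukas. As in [GHILZ26, §11.1], we use the theorem of [GIZ25] that an open part of this stack is a Fargues–Scholze chart. The tube of the boundary covers the rest, and its cohomology vanishes. Mayer–Vietoris then gives the result.

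## Notation

1. Categories are $\infty$-categories, and $\mathrm{Hom}$ denotes mapping complexes.
2. The field $k$ is an algebraic closure of the residue field of $E$. Schemes over $k$, including affine spaces, are perfect unless stated otherwise. We abbreviate "perfectly finitely presented" to pfp. A *finite cover* is a surjective finite pfp map.
3. The field $C$ is a completed algebraic closure of $k((t))$. We fix a continuous $k$-automorphism $\phi$ of $C$ with $\phi(t)=t^{1/p}$.
4. Both categories in Theorem 1.2.1, with their tensor products and dualities, arise from the case $\Lambda=\mathbb Z_\ell$ by passing to $\Lambda$-modules. **We therefore take $\Lambda=\mathbb Z_\ell$ throughout.**

# Part I. Formalism and generalities

## 2. Tubes and their cohomology

**Soft preamble.** With $\mathbb Z_\ell$-coefficients, the cohomology of a closed subset need not be the colimit of the cohomology of its neighborhoods. We prove that the colimits we need are constant, or zero, along a cofinal system. This stronger statement can be checked modulo $\ell$.

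**Technical preamble.** The two sheaf theories are recalled in §2.1 and §2.2. The geometric lemmas are in §2.3.

### 2.1. Cosheaves on cylinders

A *cylinder* is a $k$-scheme isomorphic to $X_0\times\mathbb A^I$, with $X_0$ affine and pfp and $I$ countable. Cylinders form a full subcategory $\mathrm{Cyl}$ of affine schemes. It is stable under finite products. An affine scheme that is pfp over a cylinder is again a cylinder, since it descends to some $X_0\times\mathbb A^J$ with $J\subset I$ finite.

Put $D_c(X)=\operatorname{colim}_JD^b_c(X_0\times\mathbb A^J,\mathbb Z_\ell)$. The transition functors are fully faithful. Hence $R\Gamma(X,F):=\mathrm{Hom}(\mathbb Z_\ell,F)$ is a perfect complex, equal to $\lim_nR\Gamma(X_{\text{ét}},F/\ell^n)$.

Zhu's category is
$$\mathrm{Shv}^!(X)=\mathrm{Ind}(D_c(X)^{\rm op})=\mathrm{Fun}^{\rm ex}(D_c(X),\mathrm{Sp});$$
see [Zhu25, §10] or [GHILZ26, §5.1]. Write $[F]=\mathrm{Hom}(F,-)$. The operations are determined by
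$$f^![F]=[f^*F],\qquad [F]\otimes^![F']=[F\otimes F'],\qquad \omega_X=[\mathbb Z_\ell],$$
and, for $f$ pfp, by $f_*[F]=[f_!F]$. The right adjoint $f_\flat$ of $f^!$ is precomposition with $f^*$.

The theory is extended to prestacks by limits along $f^!$. It satisfies descent for étale covers and for finite covers [Zhu25, Propositions 10.74 and 10.106].

### 2.2. Solid sheaves

For a small v-stack $T$ over $k$, let $\mathcal D_\blacksquare(T)\subset\mathcal D(T_v,\mathbb Z_\ell)$ be the category of solid sheaves, with its solid tensor product $\otimes$. We use the following facts from [FS21, §§VII.1–VII.4].

- It is stable under limits, colimits, truncations, $f^*$ and $Rf_*$. It satisfies v-descent and contains the $\ell$-power torsion étale complexes.
- The functor $f^*$ has a left adjoint $f_\natural$, which satisfies base change and the projection formula.
- Pullback along $T\times\mathrm{Spa}\,C\to T$ is fully faithful.
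- The forgetful functor to $\mathcal D(T_v,\mathbb Z)$ has a left adjoint $L$, given by extension of scalars and solidification. It is symmetric monoidal and commutes with pullback.

We apply $L$ to étale sheaves of abelian groups, viewed as v-sheaves. For $f$ étale we have $L(f_!\mathbb Z)=f_\natural\mathbb Z_\ell$. If $W\subset T$ is locally closed, $\mathbb Z_W$ denotes the constant sheaf on $W$ extended by zero. If $T$ is qcqs, then $R\Gamma(T,-)$ commutes with filtered colimits that are uniformly bounded below.

**Lemma 2.2.1.** *Let $T$ be a qcqs perfectoid space and $\rho:|T|\to[0,\infty]$ a continuous map. Tensoring with $L\mathbb Z_{\{\rho=0\}}$ or with $L\mathbb Z_{\{\rho>0\}}$ preserves $\mathcal D_\blacksquare^{\ge0}(T)$. For $M\in\mathcal D^+_\blacksquare(T)$,*
$$R\Gamma(T,M\otimes L\mathbb Z_{\{\rho=0\}})=\operatorname*{colim}_{\epsilon\to0}R\Gamma(\{\rho\le\epsilon\},M).$$

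*Proof.* Put $e=L\mathbb Z_{\{\rho=0\}}$, and let $u_\epsilon$ be the inclusion of $\{\rho<\epsilon\}$.

The fibre of $M\to Ru_{\epsilon*}u_\epsilon^*M$ vanishes on $\{\rho<\epsilon\}$, and $e$ vanishes on $\{\rho>0\}$. These two opens cover $T$, so the fibre is killed by $e\otimes-$. Hence $e\otimes M=e\otimes M'$, where $M'=\operatorname{colim}_\epsilon Ru_{\epsilon*}u_\epsilon^*M$.

Now $M'$ vanishes on $\{\rho>0\}$, so $e\otimes M'=M'$ by the projection formula. This proves both claims about $e$. Finally, $L\mathbb Z_{\{\rho>0\}}\otimes M$ is the fibre of $M\to M'$. ∎

### 2.3. Tubes

Let $X=\operatorname{Spec}R$ be a cylinder. As in [GIZ25], let $X^\dagger$ be the v-sheaf $(A,A^+)\mapsto X(A^\circ)$. Put
$$X_C=X^\dagger\times\mathrm{Spa}\,C .$$
This is an affinoid perfectoid space with ring of functions $R\widehat\otimes_kC$. The functor $X\mapsto X_C$ commutes with fibre products and takes finite covers to v-covers.

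Each $f\in R$ defines a continuous function
$$v(f):|X_C|\to[0,\infty],\qquad x\mapsto\log|f(\tilde x)|\,/\log|t(\tilde x)|,$$
where $\tilde x$ is the rank one generalization of $x$. A subset cut out by conditions $v(f)\in J$, for closed intervals $J$, is an intersection of rational subsets. It is therefore affinoid perfectoid. The automorphism $\phi$ acts on $X_C$ and multiplies every $v(f)$ by $p$.

Define $\mathrm{sp}:|X_C|\to|X|$ by $\mathrm{sp}(x)=\{f:v(f)(x)>0\}$. The *tube* of $Y\subset X$ is $]Y[\,=\mathrm{sp}^{-1}(Y)$. We call $Y$ *elementary* if $Y=V(f_1,\dots,f_m)\cap D(g)$. In that case
$$]Y[\ =\{v(f_i)>0\ \forall i,\ v(g)=0\}\ \supset\ Y_C=\{v(f_i)=\infty\ \forall i,\ v(g)=0\}.$$

Given finitely many functions on $X$, the conditions that each vanishes or does not vanish partition $X$ into elementary subsets. We call this an *elementary partition*. Any étale sheaf $\mathcal F$ on $X_C$ is then an iterated extension of the sheaves $\mathcal F\otimes\mathbb Z_{]Y[}$, with $Y$ running through the parts.

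For $F\in D_c(X)$, put $F^{\rm an}=\lim_n(F/\ell^n)^{\rm an}\in\mathcal D_\blacksquare^+(X_C)$. Here $(F/\ell^n)^{\rm an}$ is the usual analytification; it is overconvergent and comes from $X^\dagger$. The functor $F\mapsto F^{\rm an}$ is lax symmetric monoidal and commutes with pullback.

Analytification of torsion sheaves from $X$ to $X^\dagger$ is fully faithful, by [GL22, Lemma 4.1 and Proposition 4.2]; see also [GHILZ26, §4.2]. Passing to the limit over $n$ gives
$$R\Gamma(X,F)=R\Gamma(X_C,F^{\rm an}).\tag{2.1}$$

The next lemma uses the annulus argument of [FS21, §IV.5].

**Lemma 2.3.1.** *For $g\in R$, $F\in D_c(X)$ and $0<\epsilon<\infty$, restriction is an isomorphism*
$$R\Gamma(\{v(g)\le\epsilon\},F^{\rm an})\xrightarrow{\ \simeq\ }R\Gamma(\{v(g)=0\},F^{\rm an})=R\Gamma(D(g),F).$$

*Proof.* Both sides are derived $\ell$-complete, so we may replace $F$ by $F/\ell$.

Let $W\subset X^\dagger$ be the subsheaf on which $g$ is a topologically nilpotent unit. For a non-empty compact interval $J\subset(0,\infty)$, the projection $\{v(g)\in J\}\to W$ is qcqs. Its fibre over a geometric point $\mathrm{Spa}(K,K^+)$ is a limit of closed annuli in the punctured discs $\mathrm{Spa}(K,K^+)\times\mathrm{Spd}\,k((t'))$. Here $k((t'))$ runs through the finite extensions of $k((t))$ in $C$.

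The reduced $\mathbb F_\ell$-cohomology of such an annulus is spanned by the Kummer class of $t'$. This class dies in the limit, so the fibres are acyclic. By qcqs base change [Sch17, Proposition 17.6],
$$R\Gamma(\{v(g)\in J\},F^{\rm an})=R\Gamma(W,F^{\rm an}),$$
independently of $J$.

Apply this to $J=[\epsilon',\epsilon]$ and $J=\{\epsilon'\}$, for $0<\epsilon'<\epsilon$. Mayer–Vietoris shows that restriction from $\{v(g)\le\epsilon\}$ to $\{v(g)\le\epsilon'\}$ is an isomorphism. Now let $\epsilon'\to0$ and use the continuity of torsion cohomology [Sch17, Proposition 14.9]. ∎

We next use a theorem of Ito, which extends one of Huber to all characteristics. It is [Ito20, Theorem 1.2], in the precise form given in §4 there.

> Let $\mathcal X$ be an affine scheme of finite type over $O_C$, let $f_1,\dots,f_m$ be functions on it, and let $T$ be the adic generic fibre of its formal completion. For all large integers $r$, restriction from $\{|f_i|\le|t|^r\ \forall i\}\subset T$ to $\{f_i=0\ \forall i\}$ is an isomorphism on $\mathbb F_\ell$-cohomology.

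**Lemma 2.3.2.** *Let $f_1,\dots,f_m,g\in R$, and suppose that $F\in D_c(X)$ vanishes on $V(f_1,\dots,f_m)$. Let $r\in p^{\mathbb Z}$. Then for all $n\gg0$,*
$$R\Gamma(\{v(f_i)\ge r\ \forall i,\ v(g)\le p^{-n}\},F^{\rm an})=0.$$

*Proof.* Again we work modulo $\ell$, and we may assume that $F$ is a constructible $\mathbb F_\ell$-sheaf. After applying $\phi^n$, it suffices to prove the vanishing on
$$W(r)=\{v(f_i)\ge r\ \forall i,\ v(g)\le1\}$$
for all large integers $r$.

Write $X=X_0\times\mathbb A^I$ with all the data defined on $X_0$. The map $X_C\to X_{0,C}$ is qcqs, and its geometric fibres are limits of closed polydiscs. So we may assume that $X=X_0$. Choose a finite type model $R_0$ of $R$ containing the $f_i$ and $g$. Put
$$T(r)=\{|f_i|\le|t|^r\ \forall i,\ |t|\le|g|\}\subset\mathrm{Spa}(R_0\widehat\otimes_kC).$$
The diamond of $T(r)$ is a quasicompact subspace of $W(r)$ containing all its rank one points. Overconvergent sheaves therefore have the same cohomology on the two [GHILZ26, §4.4].

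Apply Ito's theorem to $\operatorname{Spec}(R_0\otimes_kO_C)[y]/(gy-t)$, and to its base change along a finite map $u$ to $\operatorname{Spec}R_0$. For $r\gg0$, restriction from $T(r)$ to $T(\infty):=\{f_i=0\ \forall i\}$ is then an isomorphism on the cohomology of $u_*\mathbb F_\ell$.

Every constructible $\mathbb F_\ell$-sheaf has a right resolution by sheaves of the form $u_*\mathbb F_\ell$. All the $T(r)$ have cohomological dimension at most $2\dim R_0$ [Hub96, §2.8], so only finitely many terms of the resolution matter. Hence restriction is an isomorphism for $F$ when $r\gg0$. But $F^{\rm an}$ vanishes on $T(\infty)$. ∎

**Lemma 2.3.3.** *Let $Y\subset X$ be elementary. Let $Q\to\,]Y[$ be a separated étale map with a compatible action of $\phi$. Every $\phi$-equivariant section over $Y_C$ extends to a $\phi$-equivariant section over $]Y[$.*

*Proof.* Let $B_r=\{v(f_i)\ge r\ \forall i,\ v(g)=0\}$. Then $Y_C=\lim_{r\to\infty}B_r$ and $\phi(B_r)=B_{pr}$.

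By [Sch17, Proposition 11.23], the section extends to a section $s$ over some $B_r$. By the same result, $\phi s=s\phi$ on $B_r$ after increasing $r$. The sections $\phi^{-n}s\phi^n$ over $B_{r/p^n}$ are therefore compatible. The interiors of these subsets in $]Y[$ cover $]Y[$, so the sections glue. ∎

## 3. From tubular sheaves to cosheaves

**Soft preamble.** Every sheaf on $X_C$ defines a cosheaf on $X$. We isolate a class of sheaves on which this construction respects pullback and tensor product.

**Technical preamble.** The functor and its lax structures are in §3.1. In §3.2 we show that these structures are strict on the class in question, and we prove the vanishing theorem used in §6.

### 3.1. The functors $\Theta_X$

For a cylinder $X$, define
$$\Theta_X:\mathcal D_\blacksquare(X_C)\to\mathrm{Shv}^!(X),\qquad\Theta_X(A)(F)=R\Gamma(X_C,F^{\rm an}\otimes A).$$
By (2.1), the natural map $\omega_X\to\Theta_X(\mathbf 1)$ is an isomorphism. For $f:X'\to X$, pullback and cup product give maps
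$$f^!\Theta_X(A)\to\Theta_{X'}(f^*A),\qquad \Theta_X(A)\otimes^!\Theta_X(A')\to\Theta_X(A\otimes A').\tag{3.1}$$

To record their coherences, let $\mathcal K(X)$ be the category of triples $(M,A,\alpha:M\to\Theta_X(A))$. If $M=\operatorname{colim}[F_i]$, the space of such $\alpha$ is $\lim_i\mathrm{Map}(\mathbf 1,F_i^{\rm an}\otimes A)$. This expression is lax symmetric monoidal in $(M,A)$ and lax natural in $X$. The category $\mathcal K(X)$ is the bifibration that it classifies.

Forming that bifibration is functorial and commutes with finite products. So $\mathcal K$ is a functor from $\mathrm{Cyl}^{\rm op}$ to symmetric monoidal categories. Its projections to $\mathrm{Shv}^!(X)$ and to $\mathcal D_\blacksquare(X_C)$ are symmetric monoidal and natural in $X$.

### 3.2. Tubular sheaves

**Definition 3.2.1.** The *tubular sheaves* are the smallest collection of étale sheaves of abelian groups on the spaces $X_C$, for $X\in\mathrm{Cyl}$, with the following properties.

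- **(T1)** It contains $\mathbb Z_{]Y[}$ for every elementary $Y\subset X$.
- **(T2)** It is closed under extensions and direct sums.
- **(T3)** It contains $\mathcal F$ if it contains $u^*\mathcal F$ for some finite cover $u:X'\to X$.

Let $\mathrm{Tub}(X)\subset\mathcal D_\blacksquare(X_C)$ be the thick subcategory generated by the $L\mathcal F$ with $\mathcal F$ tubular.

To prove a property *by induction* means to check it for (T1) and to show that it passes through (T2) and (T3). We always prove the property for all pullbacks of $\mathcal F$ at once.

By induction, tubular sheaves are torsion-free and stable under pullback. They are stable under tensor product, by induction in each variable, since $\mathbb Z_{]Y[}\otimes\mathbb Z_{]Y'[}=\mathbb Z_{]Y\cap Y'[}$.

By induction and Lemma 2.2.1, the functor $L\mathcal F\otimes-$ preserves $\mathcal D^{\ge0}_\blacksquare$. So for $T$ qcqs over $X_C$ and $F\in D_c(X)$,
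$$\mathcal F\mapsto R\Gamma(T,F^{\rm an}\otimes L\mathcal F)\ \text{ commutes with direct sums of tubular sheaves.}\tag{3.2}$$

Put $e_g=L\mathbb Z_{\{v(g)=0\}}$. We have $e_g\otimes e_h=e_{gh}$, and $L\mathbb Z_{]V(f)[}$ is the fibre of $\mathbf 1\to e_f$. Thus the objects coming from (T1) lie in the thick subcategory generated by the $e_g$.

**Proposition 3.2.2.** *The maps (3.1) are isomorphisms for $A,A'\in\mathrm{Tub}(X)$. Hence the $\Theta_X$ form a symmetric monoidal natural transformation $\mathrm{Tub}\to\mathrm{Shv}^!$ of functors on $\mathrm{Cyl}^{\rm op}$.*

*Proof.* Let $j_g:D(g)\to X$ be the inclusion. By Lemmas 2.2.1 and 2.3.1,
$$\Theta_X(e_g)(F)=R\Gamma(D(g),F),$$
compatibly with the maps from $R\Gamma(X,F)$. In other words, $\Theta_X(e_g)=[j_{g!}\mathbb Z_\ell]$ as an object under $\omega_X$.

For $A=e_g$ and $A'=e_h$, the maps (3.1) are maps under $\omega$. Each therefore corresponds to an endomorphism of $j_!\mathbb Z_\ell$ over $\mathbb Z_\ell$, for an open immersion $j$. Such an endomorphism is the identity. This settles (T1) for both maps.

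We treat the first map by induction. Step (T2) follows from (3.2).

For (T3), let $u:X_0\to X$ be a finite cover with Čech nerve $u_n:X_n\to X$, and assume the claim for $u^*A$. The objects $\Theta_{X_n}(u_n^*A)$ then form a descent datum. It descends to the object
$$\lim_nu_{n\flat}\Theta_{X_n}(u_n^*A)\in\mathrm{Shv}^!(X).$$
This object sends $F$ to $\lim_nR\Gamma(X_{n,C},F^{\rm an}\otimes A)$. By v-descent it is $\Theta_X(A)$. So the first map is an isomorphism for $u$.

Now let $f:X'\to X$ be arbitrary. The same argument applies to $f^*A$ and the cover $u':X'\times_XX_0\to X'$. The first map is also an isomorphism for $X'\times_XX_0\to X_0$, by assumption. Since $u'^!$ is conservative, it is an isomorphism for $f$.

It follows that the second map can be tested after a finite cover. Its source and target are exact in each variable and commute with direct sums of tubular sheaves. Induction in each variable shows that it is an isomorphism.

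For the last assertion, consider the triples in $\mathcal K(X)$ with $A\in\mathrm{Tub}(X)$ and $\alpha$ invertible. They form a symmetric monoidal subfunctor of $\mathcal K$, and it projects isomorphically to $\mathrm{Tub}$. ∎

**Proposition 3.2.3.** *Let $Z\subset X$ be a pfp closed subscheme, and let $F\in D_c(X)$ vanish on $Z$. Then $R\Gamma(\,]Z[\,,F^{\rm an}\otimes A)=0$ for all $A\in\mathrm{Tub}(X)$.*

*Proof.* Write $Z=V(f_1,\dots,f_m)$, and put $B_r=\{v(f_i)\ge r\ \forall i\}$ for $r\in p^{\mathbb Z}$. The interiors of the $B_r$ exhaust $]Z[$. So it suffices to show that $R\Gamma(B_r,F^{\rm an}\otimes L\mathcal F)=0$ for every $r$ and every tubular $\mathcal F$.

We argue by induction. For $e_g$, apply Lemma 2.2.1 on $B_r$ and then Lemma 2.3.2. Step (T2) follows from (3.2). Step (T3) follows from v-descent along the preimages of $B_r$ in the Čech nerve. ∎

# Part II. The argument

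## 4. Local Langlands categories

We list the results about $\mathrm{Bun}_G$ and $\mathfrak B(G)$ that we use. They are proved in [FS21], [Zhu25] and [GIZ25] for all connected reductive groups. The letter $K$ now denotes a compact open pro-$p$ subgroup of $G_b(E)$, and we put $\text{c-Ind}_K=\mathbb Z_\ell[G_b(E)/K]$.

### 4.1. The analytic category

Write $\mathcal D_G=\mathcal D_{\rm lis}(\mathrm{Bun}_G)\subset\mathcal D_\blacksquare(\mathrm{Bun}_G)$. Lisse sheaves are stable under colimits, tensor products and pullback. They include $u_\natural\mathbb Z_\ell$ for open immersions $u$.

- **(A1)** [FS21, Proposition VII.7.1]. The projection $\mathrm{Bun}_G^b\to[*/G_b(E)]$ and its standard section $s_b$ identify lisse sheaves on both stacks with $\mathrm{Rep}(G_b(E))$. For a smooth $G_b(E)$-set $S$, the representation $\mathbb Z_\ell[S]$ corresponds to $L$ of the étale sheaf $\mathbb Z[S]$.
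- **(A2)** [FS21, §V.3 and Proposition VII.7.2]. There is a cohomologically smooth chart $\pi_b:\mathcal M_b\to\mathrm{Bun}_G$ with image the open substack $\mathrm{Bun}_G^{\le b}$. The preimage $o_b$ of $\mathrm{Bun}_G^b$ is a closed section of the projection $q_b:\mathcal M_b\to[*/G_b(E)]$. The functor $j_{b\sharp}=\pi_{b\natural}q_b^*$ is left adjoint to $j_b^*$, and the unit is an isomorphism.
- **(A3)** [FS21, Propositions VII.7.3 and VII.7.4]. The $j_b^*$ are jointly conservative. The functor $j_b^*$ identifies the objects whose other stalks vanish with $\mathrm{Rep}(G_b(E))$; its inverse is $j_{b!}$. The objects $j_{b!}\text{c-Ind}_K$ are compact generators.
- **(A4)** [FS21, Proposition VII.6.7 and the proof of Proposition VII.7.2]. A lisse sheaf on $\mathcal M_b$ that vanishes on $o_b$ and on its complement is zero.

The object $\mathbf 1_b:=L\mathbb Z_{\mathrm{Bun}_G^b}$ is lisse. By (A3), $\mathbf 1_b\otimes A=j_{b!}j_b^*A$ for all $A\in\mathcal D_G$. In particular,
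$$j_{b!}V=\mathbf 1_b\otimes j_{b\sharp}V=\pi_{b\natural}(L\mathbb Z_{o_b}\otimes q_b^*V).\tag{4.1}$$

### 4.2. The schematic category

The stack $\mathfrak B(G)$ is the étale sheafification of the quotient prestack $LG/\mathrm{Ad}_\varphi LG$, where $LG$ is the loop group. Fix an Iwahori model $\mathcal I$ of $G$. Let $\mathrm{Nt}:\mathrm{Sht}=LG/\mathrm{Ad}_\varphi L^+\mathcal I\to\mathfrak B(G)$ be the Newton map. The following facts are from [Zhu25, §3]; see also the summary in [GHILZ26, §8.3].

- **(Z1)** The map $i_b$ is a pfp locally closed immersion, and $\mathfrak B(G)_b=\mathbb BG_b(E)$. Under $\mathrm{Shv}^!(\mathfrak B(G)_b)=\mathrm{Rep}(G_b(E))$, the functor $\dot b^!$ is the forgetful functor.
- **(Z2)** The $i_b^!$ are jointly conservative. The functor $i_{b*}$ is fully faithful, and its image consists of the objects killed by all $i_{b'}^!$ with $b'\ne b$. The objects $i_{b*}\text{c-Ind}_K$ are compact generators.
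- **(Z3)** Let $w$ be a straight element of the Iwahori–Weyl group representing $b$. Then $\mathrm{Sht}_{\le w}$ maps to $\mathfrak B(G)_{\le b}$. The preimage of $\mathfrak B(G)_b$ is the open substack $\mathrm{Sht}_w=\mathbb BI_b$, for an Iwahori subgroup $I_b\subset G_b(E)$. The functor $\mathrm{Nt}_*$ is left adjoint to $\mathrm{Nt}^!$. For $K\subset I_b$ and $h:\mathbb BK\to\mathrm{Sht}_{\le w}$, we have $\mathrm{Nt}_*h_*\omega=i_{b*}\text{c-Ind}_K$.

### 4.3. The map $\sigma$

Extend $\dagger$ to prestacks by colimits. Do the same for $\diamondsuit$, where $X^\diamondsuit(A,A^+)=X(A)$ for affine $X$. Pulling an isocrystal back to the Fargues–Fontaine curve defines a map $\sigma:\mathfrak B(G)^\dagger\to\mathrm{Bun}_G$, natural in $G$. We use the following facts from [GIZ25]; see also [GHILZ26, §§7.5, 11.1, 11.2].

- **(G1)** The map $\sigma$ sends an isocrystal over the ring of integers of a geometric point to the class of its special fibre. Its restriction to $\mathfrak B(G)_b^\dagger=[*/G_b(E)]$ is $s_b$.
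- **(G2)** We have $\mathfrak B(G)^\dagger\times_{\mathfrak B(G)^\diamondsuit}\mathfrak B(G)_b^\diamondsuit=\mathcal M_b$. Here $\sigma$ induces $\pi_b$, and the second projection is $q_b$. Moreover $\mathrm{Sht}_{\le w}^\dagger=\mathfrak B(G)^\dagger\times_{\mathfrak B(G)^\diamondsuit}\mathrm{Sht}_{\le w}^\diamondsuit$.

For a cylinder $X$ over $\mathfrak B(G)$, we also write $\sigma:X_C\to\mathrm{Bun}_G$. Let $X_b\subset X$ denote the Newton stratum. Then (G1) gives
$$\sigma^{-1}(\mathrm{Bun}_G^b)=\ ]X_b[\,.\tag{4.2}$$

## 5. Constructing the functor

### 5.1. Cylinders suffice

**Lemma 5.1.1.** *We have $\mathrm{Shv}^!(\mathfrak B(G))=\lim\mathrm{Shv}^!(X)$, where the limit runs over all cylinders $X$ mapping to the prestack $LG/\mathrm{Ad}_\varphi LG$.*

*Proof.* The ind-affine scheme $LG$ is the filtered union of the preimages $X$ of finite unions of Schubert varieties. Each such $X$ is affine. It is the limit of its quotients $X_n$ by the congruence subgroups of $L^+\mathcal I$.

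The $X_n$ are pfp, and they are affine for large $n$ [Stacks, Tag 01Z6]. For $n\ge1$, the map $X_{n+1}\to X_n$ is a torsor under a vector group. It is trivial once $X_n$ is affine. Thus $X$ is a cylinder, and so is $L^+\mathcal I$.

The prestack $LG/\mathrm{Ad}_\varphi LG$ is the geometric realization of $LG^{\bullet+1}$, so it is built from cylinders by colimits. For a prestack $\mathcal Y$, consider the map $\operatorname{colim}_{X\in\mathrm{Cyl}_{/\mathcal Y}}X\to\mathcal Y$. It commutes with colimits in $\mathcal Y$ and is an isomorphism when $\mathcal Y$ is a cylinder. It is therefore an isomorphism for our prestack. We conclude by étale descent. ∎

### 5.2. Sheaves from $\mathrm{Bun}_G$ are tubular

For a smooth $G_b(E)$-set $S$, let $\mathcal N_{b,S}$ be the étale sheaf $\mathbb Z[S]$ on $\mathrm{Bun}_G^b$, extended by zero to $\mathrm{Bun}_G$.

**Lemma 5.2.1.** *We have $j_{b!}\mathbb Z_\ell[S]\simeq L\mathcal N_{b,S}$.*

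*Proof.* Put $V=\mathbb Z_\ell[S]$ and $N=L\mathcal N_{b,S}$. Since $o_b$ is a section of $q_b$, we have $\pi_b^*N=L\mathbb Z_{o_b}\otimes q_b^*V$. This is lisse. By (4.1), the counit $\pi_{b\natural}\pi_b^*N\to N$ is a map $c:j_{b!}V\to N$.

The source and target of $\pi_b^*c$ are lisse and vanish off $o_b$. On $o_b$, the triangle identity shows that $\pi_b^*c$ is left inverse to the unit $V\to j_b^*j_{b\sharp}V$. That unit is an isomorphism. So $\pi_b^*c$ is an isomorphism, by (A4).

The map $\pi_b$ is a v-cover of $\mathrm{Bun}_G^{\le b}$. Both $j_{b!}V$ and $N$ are $\natural$-extensions from this open substack. Hence $c$ is an isomorphism. ∎

**Lemma 5.2.2.** *Let $X$ be a cylinder, $W\subset X$ a constructible locally closed subscheme, and $Q\to W$ a surjective étale map. There are a finite cover $X'\to X$ and an elementary partition of $X'$ such that the preimage of $W$ is a union of parts, each of which lifts to $Q$.*

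*Proof.* Choose a cofiltered limit $\overline X\to X$ of finite covers such that all residue fields of $\overline X$ are algebraically closed. One obtains it by successively adjoining roots of monic polynomials.

Every point of $\overline X$ over $W$ lifts to $Q$. The spectrum of its residue field is the limit of the elementary subsets containing it. So the lift extends to one of these subsets.

By compactness of the constructible topology, finitely many such subsets cover the preimage of $W$. These subsets and their lifts descend to a finite cover $X'$. Take the partition defined by the functions that cut them out. ∎

**Proposition 5.2.3.** *For every cylinder $X$ over $\mathfrak B(G)$, the sheaf $\sigma^*\mathcal N_{b,S}$ is tubular.*

*Proof.* Let $P\to X_b$ be the $G_b(E)$-torsor classified by the map to $\mathfrak B(G)_b$. By (4.2), $\sigma$ gives a $\phi$-equivariant $G_b(E)$-torsor $\mathcal P\to\,]X_b[$. By (G1), its restriction to $(X_b)_C$ is the analytification of $P$. The sheaf $\mathcal F=\sigma^*\mathcal N_{b,S}$ is the twist of $\mathbb Z[S]$ by $\mathcal P$, extended by zero.

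Fix $K$, and apply Lemma 5.2.2 to $P/K\to X_b$. By (T2) and (T3), it suffices to treat $\mathcal F\otimes\mathbb Z_{]Y[}$, where $Y\subset X_b$ is elementary and $P/K$ has a section over $Y$.

This section reduces $P|_Y$ to a $K$-torsor $Q$. By Lemma 2.3.3, it extends to a $\phi$-equivariant section of $\mathcal P/K$ over $]Y[$. We obtain a $\phi$-equivariant $K$-torsor $\mathcal Q$ on $]Y[$ that reduces $\mathcal P$ and extends the analytification of $Q$. Hence
$$\mathcal F\otimes\mathbb Z_{]Y[}=\bigoplus_{O\in K\backslash S}\mathcal F_O,$$
where $\mathcal F_O$ is the twist of $\mathbb Z[O]$ by $\mathcal Q$, extended by zero. By (T2), it suffices to treat one $\mathcal F_O$.

The orbit $O$ is finite, so some open normal subgroup $K'\subset K$ acts trivially on it. Apply Lemma 5.2.2 to $Q/K'\to Y$. Over each resulting part $Y'$, the torsor $Q/K'$ has a section. By Lemma 2.3.3, $\mathcal Q/K'$ is trivial over $]Y'[$. After a finite cover, $\mathcal F_O$ is therefore an iterated extension of sheaves $\mathbb Z_{]Y'[}^{\oplus O}$. So it is tubular. ∎

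### 5.3. Definition of $\Theta$

Let $\mathcal C_G\subset\mathcal D_G$ be the full subcategory of objects $A$ such that every $j_b^*A$ lies in the thick subcategory generated by the $\mathbb Z_\ell[S]$, with $S$ a countable smooth $G_b(E)$-set. It is essentially small and stable. It contains the unit and all compact objects, and it is closed under tensor products. Pullback along a homomorphism $H\to G$ maps $\mathcal C_G$ to $\mathcal C_H$.

Let $A\in\mathcal C_G$, and let $X$ be a cylinder over $\mathfrak B(G)$. The image of $X_C$ meets only finitely many strata. So $\sigma^*A$ is a finite iterated extension of objects $\sigma^*j_{b!}j_b^*A$. By Lemma 5.2.1 and Proposition 5.2.3, $\sigma^*A\in\mathrm{Tub}(X)$.

Proposition 3.2.2 and Lemma 5.1.1 now give an exact symmetric monoidal functor
$$\Theta^0:\ \mathcal C_G\xrightarrow{\ \sigma^*\ }\lim_X\mathrm{Tub}(X)\xrightarrow{\ (\Theta_X)\ }\lim_X\mathrm{Shv}^!(X)=\mathrm{Shv}^!(\mathfrak B(G)),$$
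natural in $G$.

**Proposition 5.3.1.** *The functor $\Theta^0$ extends uniquely to a colimit-preserving symmetric monoidal functor $\Theta=\Theta_G:\mathcal D_G\to\mathrm{Shv}^!(\mathfrak B(G))$. This functor is $\mathbb Z_\ell$-linear and satisfies (1) and (2) of Theorem 1.2.1.*

*Proof.* Take $X=\operatorname{Spec}k$, mapping to $\mathfrak B(G)$ by $\dot b$. Then $X_C=\mathrm{Spa}\,C$, and by definition
$$\dot b^!\Theta^0(A)=R\Gamma(\mathrm{Spa}\,C,\sigma^*A).\tag{5.1}$$
The right side is the complex underlying $j_b^*A$. The identification is equivariant for the abstract group $\mathrm{Aut}(\dot b)=G_b(E)$.

The colimit functor $\mathrm{Ind}(\mathcal C_G)\to\mathcal D_G$ is symmetric monoidal. It is a localization, because $\mathcal C_G$ contains the compact objects. By (5.1) and the joint conservativity of the $\dot b^!$, the ind-extension of $\Theta^0$ kills its kernel. This gives $\Theta$ and its uniqueness, and (5.1) remains true for $\Theta$.

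Naturality in $G$ passes from $\Theta^0$ to $\Theta$, which proves (2). For the trivial group, $\Theta$ is the identity of $\mathcal D(\mathbb Z_\ell)$. Naturality for $G\to1$ therefore gives $\mathbb Z_\ell$-linearity.

By (5.1) and (Z2), we have $\Theta j_{b!}=i_{b*}\alpha$, where $\alpha=i_b^!\Theta j_{b!}$ is a colimit-preserving endofunctor of $\mathrm{Rep}(G_b(E))$. By (5.1), $\alpha$ is $t$-exact. By the equivariance in (5.1), its restriction to the heart is isomorphic to the identity. Now $\mathrm{Rep}(G_b(E))$ is the derived category of its heart, and the heart has the compact projective generators $\text{c-Ind}_K$. So $\alpha\simeq\mathrm{id}$.

Finally, both maps in
$$A\leftarrow L\mathbb Z_{\mathrm{Bun}_G^{\le b}}\otimes A\to j_{b!}j_b^*A$$
become isomorphisms under $j_b^*$. By (5.1), they become isomorphisms under $i_b^!\Theta$. Thus $i_b^!\Theta\simeq\alpha j_b^*\simeq j_b^*$. ∎

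## 6. Proof of the equivalence

### 6.1. Maps out of the generators

Fix $b$, and take $w$, $K\subset I_b$ and $h$ as in (Z3).

**Proposition 6.1.1.** *There is an isomorphism, natural in $A\in\mathcal C_G$,*
$$\mathrm{Hom}(i_{b*}\text{c-Ind}_K,\Theta A)\simeq\mathrm{Hom}(j_{b!}\text{c-Ind}_K,A).$$

*Proof.* Put $\mathcal S=\mathrm{Sht}_{\le w}$ and $\mathcal S_C=\mathcal S^\dagger\times\mathrm{Spa}\,C$. We omit pullbacks of $A$ from the notation.

The stack $\mathcal S$ is presented by the simplicial cylinder $X_n=LG_{\le w}\times(L^+\mathcal I)^n$. The map $h$ is finite étale onto an open substack. So $F=h_!\mathbb Z_\ell$ is a compatible system of objects $F_n\in D_c(X_n)$, and $h_*\omega$ restricts to $[F_n]$ on $X_n$. By (Z3), descent, and the definition of $\Theta$,
$$\mathrm{Hom}(i_{b*}\text{c-Ind}_K,\Theta A)=\lim_n\mathrm{Hom}([F_n],\Theta_{X_n}(A))=\lim_nR\Gamma(X_{n,C},F_n^{\rm an}\otimes A)=R\Gamma(\mathcal S_C,F^{\rm an}\otimes A).$$

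Let $Z=\mathcal S\setminus\mathrm{Sht}_w$. Consider the following two open substacks of $\mathcal S_C$:
$$U=(\mathcal S^\dagger\times_{\mathcal S^\diamondsuit}\mathrm{Sht}_w^\diamondsuit)\times\mathrm{Spa}\,C,\qquad ]Z[\ =\sigma^{-1}(\mathrm{Bun}_G^{<b}).$$
By (Z3) and (4.2), the second pulls back in $X_{n,C}$ to the tube of the preimage of $Z$.

These opens cover $\mathcal S_C$. Indeed, a geometric point gives a map from the spectrum of a valuation ring to $\mathcal S$. If the special point misses the closed substack $Z$, so does the generic point.

Proposition 3.2.3 on each $X_n$ gives $R\Gamma(\,]Z[\,,F^{\rm an}\otimes A)=0$. By Mayer–Vietoris,
$$R\Gamma(\mathcal S_C,F^{\rm an}\otimes A)=\mathrm{fib}\big(R\Gamma(U,F^{\rm an}\otimes A)\to R\Gamma(U\cap\,]Z[\,,F^{\rm an}\otimes A)\big).$$

Put $\mathcal M_K=\mathcal M_b\times_{[*/G_b(E)]}[*/K]$. Let $\mathcal M_K^\circ$ be the preimage of $\mathcal M_b\setminus o_b$. By (G2), the base change of $h$ to $U$ is a finite étale cover
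$$\mathcal M_K\times\mathrm{Spa}\,C\to U$$
over $\mathrm{Bun}_G$. The sheaf $F^{\rm an}|_U$ is the direct image of $\mathbb Z_\ell$ along this cover. The preimage of $]Z[$ is $\mathcal M_K^\circ\times\mathrm{Spa}\,C$.

Base change to $C$ does not affect cohomology. So the fibre above equals
$$\mathrm{fib}\big(R\Gamma(\mathcal M_K,A)\to R\Gamma(\mathcal M_K^\circ,A)\big).$$
The sheaf $q_b^*\text{c-Ind}_K$ is the $\natural$-pushforward of $\mathbb Z_\ell$ from $\mathcal M_K$. By (4.1), this last fibre is $\mathrm{Hom}(j_{b!}\text{c-Ind}_K,A)$. ∎

### 6.2. Proof of Theorem 1.2.1

Put $R=j_{b!}\text{c-Ind}_K$. By Proposition 5.3.1, $\Theta R\simeq i_{b*}\text{c-Ind}_K$. For $A\in\mathcal C_G$, consider the composite
$$\mathrm{Hom}(R,A)\xrightarrow{\ \Theta\ }\mathrm{Hom}(\Theta R,\Theta A)\xrightarrow{\ \simeq\ }\mathrm{Hom}(R,A),$$
where the second map comes from Proposition 6.1.1. It is natural in $A$. By Yoneda's lemma, it is precomposition with an endomorphism $\varepsilon$ of $R$.

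For $A=R$ the first map is an isomorphism, since $\Theta j_{b!}\simeq i_{b*}$ and both $j_{b!}$ and $i_{b*}$ are fully faithful. So right multiplication by $\varepsilon$ is bijective on the ring $H^0\mathrm{End}(R)$. Hence $\varepsilon$ is invertible, and the first map is an isomorphism for every $A\in\mathcal C_G$.

As $b$ and $K\subset I_b$ vary, the objects $R$ are compact generators of $\mathcal D_G$. The objects $\Theta R$ are compact generators of $\mathrm{Shv}^!(\mathfrak B(G))$. We have shown that $\Theta$ is fully faithful on these generators, and it preserves colimits. It is therefore an equivalence. The other assertions were proved in Proposition 5.3.1. ∎

## 7. Properties and applications of the equivalence

### 7.1. Duality

Each of the two dualities comes from a Frobenius structure. This is a colimit-preserving linear functional $\lambda$ such that the pairing $\lambda(A\otimes B)$ identifies the category with its dual. The dual of a compact object $A$ is defined by $\mathrm{Hom}(\mathbb DA,B)=\lambda(A\otimes B)$.

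On $\mathcal D_G$, the functional $\lambda_{\rm FS}$ is the left adjoint of the constant sheaf functor [FS21, Proposition VII.7.6]. On $\mathrm{Shv}^!(\mathfrak B(G))$, it is the functional $\lambda_{\rm Zhu}$ of [Zhu25, §3.4.2].

Put $d_b=\langle2\rho,\nu_b\rangle$. This is a positive integer unless $b$ is basic. The two characters of [GHILZ26, §§8.2–8.3] are characterized by
$$\lambda_{\rm FS}(j_{b!}V)=(V\otimes\delta_b^{\rm FS})_{G_b(E)}[2d_b],\qquad\lambda_{\rm Zhu}(i_{b*}V)=(V\otimes\delta_b^{\rm Zhu})_{G_b(E)}[2d_b].\tag{7.1}$$
The character is suppressed in [Zhu25, Proposition 3.84]; see [GHILZ26, §8.3].

The formulas (7.1) also hold over $\mathbb Z_\ell$. Each left side is a Frobenius structure on $\mathrm{Rep}(G_b(E))$. It is therefore a twist of derived coinvariants by an invertible object, and that object is determined by its reductions modulo $\ell^n$.

**Lemma 7.1.1.** *If $b$ is basic, then $\delta_b^{\rm FS}=\delta_b^{\rm Zhu}=1$.*

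*Proof.* The map $j_b$ is an open immersion. So $\lambda_{\rm FS}j_{b!}$ is left adjoint to the trivial representation functor, and $\delta_b^{\rm FS}=1$.

For the other character we recall Zhu's construction. The terms of the Čech nerve of $\mathrm{Nt}$ classify chains of modifications of $\mathcal I$-torsors. On the locus where these are bounded by $w_0,\dots,w_n$, the functional is $\mathrm{Hom}(\Lambda^{\rm can},-)$ on compact objects. Here $\Lambda^{\rm can}$ is the $!$-pullback of the product of the equivariant constant sheaves on the Schubert varieties of the $w_i$. The functionals are glued using the canonical identifications of constant sheaves under convolution and Frobenius.

If all the $w_i$ have length zero, the Schubert varieties are points. On that locus $\Lambda^{\rm can}$ is the unit $\omega$, with its tautological gluing.

Since $b$ is basic, the element $w$ of (Z3) has length zero, and $\mathbb BI_b$ is closed in $\mathrm{Sht}$. Restrict $\Lambda^{\rm can}$ to the Čech nerve of $\mathbb BI_b\to\mathbb BG_b(E)$. This gives the descent datum of a character. The trivial descent datum yields derived coinvariants [Zhu25, Proposition 3.56], so this character is $(\delta_b^{\rm Zhu})^{-1}$.

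Let $N\subset G_b(E)$ be the stabilizer of the alcove of $I_b$. The Čech nerve of $\mathbb BI_b\to\mathbb BN$ lies in the length zero locus. Hence $\delta_b^{\rm Zhu}$ is trivial on $N$.

By Bruhat–Tits theory, $G_b(E)=G_b(E)^0N$, where $G_b(E)^0$ carries a Tits system with Borel subgroup $I_b$. The kernel of $\delta_b^{\rm Zhu}$ meets $G_b(E)^0$ in a normal subgroup containing $I_b$. Parabolic subgroups of a Tits system are self-normalizing, so this subgroup is all of $G_b(E)^0$. Thus $\delta_b^{\rm Zhu}=1$. ∎

*Proof of Theorem 1.2.2.* Since $\Theta$ is a symmetric monoidal equivalence, $\lambda_{\rm FS}$ and $\lambda_{\rm Zhu}\Theta$ are both Frobenius structures on $\mathcal D_G$. Hence there are unique objects $\mathcal L$ and $\mathcal L'$ with
$$\lambda_{\rm Zhu}\Theta=\lambda_{\rm FS}(\mathcal L\otimes-),\qquad\lambda_{\rm FS}=\lambda_{\rm Zhu}\Theta(\mathcal L'\otimes-).$$
Uniqueness gives $\mathcal L\otimes\mathcal L'\simeq\mathbf 1$.

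We have $\mathcal L\otimes j_{b!}V=j_{b!}(j_b^*\mathcal L\otimes V)$. So Theorem 1.2.1(1) and (7.1) give
$$j_b^*\mathcal L=\chi_b:=\delta_b^{\rm Zhu}\otimes(\delta_b^{\rm FS})^{-1}.$$
Both assertions of the theorem will follow once we show that $\mathcal L\simeq\mathbf 1$. By Lemma 7.1.1, this holds on the semistable locus $\mathrm{Bun}_G^{\rm ss}$.

Build $\mathrm{Bun}_G$ from $\mathrm{Bun}_G^{\rm ss}$ as an increasing union of open substacks, adding one stratum at a time. When the stratum $b$ is added, the fibre of the restriction map on the cohomology of $\mathcal L$ is
$$\mathrm{Hom}(\mathbf 1_b,\mathcal L)=\mathrm{Hom}(j_{b!}\chi_b^{-1},\mathbf 1)=\mathrm{Hom}(\lambda_{\rm FS}(j_{b!}\chi_b^{-1}),\mathbb Z_\ell).$$
By (7.1), it lies in degrees $\ge2d_b\ge2$. Passing to the limit, we find that
$$H^0(\mathrm{Bun}_G,\mathcal L)\to H^0(\mathrm{Bun}_G^{\rm ss},\mathcal L)$$
is bijective. The same argument applies to $\mathcal L^{-1}$ and to $\mathbf 1$.

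A trivialization of $\mathcal L$ on $\mathrm{Bun}_G^{\rm ss}$ and its inverse therefore extend to $\mathrm{Bun}_G$, and the extensions are still inverse to each other. ∎

### 7.2. Semi-orthogonal decompositions and $t$-structures

The compatibilities proved for $\pitchfork$ in [GHILZ26, §1.2] have the following counterparts for all $G$ and $\Lambda$. We use the notation of that paper.

**Corollary 7.2.1.** *The equivalence $\Theta$ matches the adjoint triples*
$$(j_b^\flat\dashv j_{b!}\dashv j_b^!)\ \leftrightarrow\ (i_b^*\dashv i_{b*}\dashv i_b^\sharp),\qquad(j_{b\sharp}\dashv j_b^*\dashv j_{b*})\ \leftrightarrow\ (i_{b!}\dashv i_b^!\dashv i_{b\flat}),$$
*with no twist on the strata. It identifies:*

1. *ULA objects on $\mathrm{Bun}_G$ with admissible objects on $\mathfrak B(G)$;*
2. *the tame subcategories of the two sides, and likewise the unipotent subcategories;*
3. *the perverse $t$-structure on each side with the exceptional $t$-structure on the other.*

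*Proof.* The first assertion follows from Theorem 1.2.1(1) by passing to adjoints. The subcategories and $t$-structures in question are defined by the same conditions on the matched functors [GHILZ26, §12]. ∎

**Corollary 7.2.2.** *Let $G$ be quasi-split and let $\Lambda$ be killed by a power of $\ell$. Then $\pitchfork\,i_{b*}\simeq j_{b!}$ and $\pitchfork\,i_{b!}\simeq j_{b\sharp}$ as functors on $\mathrm{Rep}(G_b(E))$.*

*Proof.* By [GHILZ26, Corollary 1.2.8 and Proposition 1.2.13], these formulas hold up to a twist by $\chi_b$. That character is trivial by Theorem 1.2.2. ∎

## References

[AL22] T. Abe, C. Lazda, *A comparison between compactly supported rigid and $\mathcal D$-module cohomology*, arXiv:2208.10137.

[FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GHILZ26] I. Gleason, L. Hamann, A. B. Ivanov, J. Lourenço, K. Zou, *On the schematic and analytic constructions of the local Langlands category*, arXiv:2606.02799.

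[GIZ25] I. Gleason, A. B. Ivanov, F. Zillinger, *Meromorphic vector bundles on the Fargues–Fontaine curve*, arXiv:2307.00887.

[GL22] I. Gleason, J. Lourenço, *Tubular neighborhoods of local models*, Duke Math. J. 173 (2024).

[HI24] L. Hamann, N. Imai, *Dualizing complexes on the moduli of parabolic bundles*, preprint, 2024.

[Hub96] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[Ito20] K. Ito, *Uniform local constancy of étale cohomology of rigid analytic varieties*, arXiv:2008.07794.

[LS16] B. Le Stum, *Constructible isocrystals*, arXiv:1601.07046.

[Sch17] P. Scholze, *Étale cohomology of diamonds*, arXiv:1709.07343.

[Stacks] The Stacks Project Authors, *The Stacks Project*.

[Zhu25] X. Zhu, *Tame categorical local Langlands correspondence*, arXiv:2504.07482.
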